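\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\oo}{\mathcal{O}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathcal{E}}
\newcommand{\ff}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title{On nef vector bundles on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify nef vector bundles of arbitrary rank on $\p^n$ with $c_1\leq(1-\eps)n$, for every $\eps>0$ and $n$ large. All of them are globally generated and have a two-term resolution by sums of line bundles. The range of the classification is asymptotically sharp.
\end{abstract}
\maketitle

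\section{Main result}

We prove the following classification, in which the rank is unrestricted.

\begin{thm}\label{thm:main}
For every $0<\eps<1$ there is an integer $n_0(\eps)$ with the following property. Let $\e$ be a nef vector bundle on $\p^n$, $n\geq 3$. Assume that either
\begin{enumerate}
\item[(i)] $c_1(\e)\leq(1-\eps)n$ and $n\geq n_0(\eps)$, or
\item[(ii)] $c_1(\e)\leq n/2$.
\end{enumerate}
Then there is an exact sequence
\begin{equation}\label{eq:standard}
0\to\bigoplus_{j=1}^q\oo_{\p^n}(-b_j)\to\bigoplus_{i=1}^p\oo_{\p^n}(a_i)\oplus\oo_{\p^n}^{\oplus N}\to\e\to 0
\end{equation}
with $p,q,N\geq 0$ and $a_i,b_j\geq 1$. In particular, $\e$ is globally generated.
\end{thm}

Conversely, every bundle given by \eqref{eq:standard} is nef, with $c_1=\sum a_i+\sum b_j$. The bundle $\Omega_{\p^n}(2)$ is nef, has $c_1=n-1$ and admits no such resolution, so $1-\eps$ cannot be replaced by $1$.

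For a globally generated bundle $\G$, let $P(\G)$ denote the dual of the kernel of $H^0(\G)\otimes\oo_{\p^n}\to\G$. For instance, $P(\oo_{\p^n}(1))=T_{\p^n}(-1)$.

\begin{cor}\label{cor:main}
Let $\e$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item[(i)] If $h^0(\e^*)=h^1(\e^*)=0$ then $\e=\bigoplus_i\oo_{\p^n}(a_i)\oplus\bigoplus_jP(\oo_{\p^n}(b_j))$.
\item[(ii)] In general, $\e$ is the quotient of $\G\oplus\oo_{\p^n}^{\oplus h^0(\e^*)}$ by a trivial subbundle, with $\G$ as in (i).
\item[(iii)] If the rank of $\e$ is less than $n$ then $\e$ is a sum of line bundles.
\end{enumerate}
\end{cor}

Globally generated bundles on $\p^n$ were classified for $c_1\leq 2$ in \cite{su1}, for $c_1=3$ in \cite{su2} and \cite{a-m}, for $c_1=4$ in \cite{a-c-m1}, and for $c_1=5$, $n\geq 4$ in \cite{a-c-m2}. Anghel, Coand\u a and Manolache conjectured the answer for all $c_1\leq n-1$ \cite[Conjecture 0.3]{a-c-m1}. In the range of Theorem \ref{thm:main}, Corollary \ref{cor:main}(i) gives the list they predicted, without assuming global generation.

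Nef bundles are harder to handle, since they need not have any section. They were classified for $c_1\leq 2$ by Peternell, Szurek and Wi\'sniewski \cite{p-s-w}. The case $c_1=3$ was studied by Ohno \cite{ohn}, who found examples on $\p^2$ that are not globally generated. For larger $c_1$, global generation is known when $c_1+\operatorname{rk}\e\leq n+1$ (see \cite[Proposition 4.3]{kan}). The sources of our methods are listed in Remark \ref{rem:methods}.

\section{Proof of Theorem \ref{thm:main}}

The ground field is $\mathbb C$. Throughout, $\e$ is a nef bundle of rank $r$ on $\p^n$, $n\geq 3$, with $c:=c_1(\e)\leq n-2$. Let $\pi\colon X=\p(\e)\to\p^n$ be the bundle of one-dimensional quotients, so that a point over $x$ is the class $[\lambda]$ of a non-zero $\lambda\in\e_x^*$. Let $\xi$ be the tautological class and $h$ the pull-back of the hyperplane class. Every combination of $\xi$ and $h$ with positive coefficients is ample, and
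$$-K_X=r\xi+(n+1-c)h.$$
Put $s_k=\xi^{r-1+k}h^{n-k}$ for $0\leq k\leq n$, and $s_k=0$ for $k<0$. Then $S(t):=\sum s_kt^k$ is the inverse of $c_{-t}(\e)$ modulo $t^{n+1}$. For a partition $\mu$ with $\ell(\mu)$ parts and $\mu_1+\ell(\mu)\leq n+1$, we define the number $s_\mu=\det(s_{\mu_i-i+j})$.

We call $\e$ \emph{standard} if it fits in a sequence \eqref{eq:standard}, and \emph{numerically standard} if
\begin{equation}\label{eq:numerical}
c_t(\e)\equiv\prod_{i=1}^p(1+a_it)\Big/\prod_{j=1}^q(1-b_jt)\pmod{t^{n+1}}
\end{equation}
for some positive integers $a_i,b_j$. We will first prove \eqref{eq:numerical}. Then we will embed $\bigoplus\oo(a_i)$ in $\e$, and finally show that the quotient is globally generated.

\begin{lem}[Reduction to large rank]\label{lem:reduction}
If $\e\oplus\oo$ is standard then so is $\e$.
\end{lem}

\begin{proof}
The inclusion $\oo\to\e\oplus\oo$ lifts to a nowhere vanishing section of $\bigoplus\oo(a_i)\oplus\oo^{\oplus N}$. As $p\leq c<n$, its component in $\oo^{\oplus N}$ is non-zero. Dividing by this section gives the resolution of $\e$.
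\end{proof}

So we may, and do, assume that $r>n$ and that $\e$ has a trivial summand.

We will often differentiate sections, in the following sense. Let $\ff$ be a vector bundle on an open subset of $\p^n$. In a local frame of $\ff$, a section $\sigma$ of $\ff(-k)$ is a vector of homogeneous functions of degree $-k$ on an open cone in $\mathbb C^{n+1}$. Suppose that its partial derivatives of order less than $i$ vanish on a reduced subscheme $W$. By the Leibniz rule, each derivative of order $i$ then restricts to a section of $\ff(-k-i)|_W$ that does not depend on the frame. The same holds if we only use the derivatives $\partial_v^i$ in one direction $v\in\mathbb C^{n+1}$.

Let $k_0$ be the largest integer $k\geq 1$ with $h^0(\e(-k))\neq 0$, or $k_0=0$ if there is none. Restriction to a general line shows that $k_0\leq c$. Kodaira vanishing on $X$ kills the higher cohomology of $\e(-k)$ for $k\leq n-c$, and this can be improved by $k_0$.

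\begin{prop}\label{prop:vanishing}
We have $h^j(\e(-k))=0$ for all $j>0$ and $k\leq k_0+n-c$.
\end{prop}

\begin{proof}
By a \emph{boundary} we mean a divisor $\Delta=\sum\alpha_lD_l$ with $D_l\in|\xi-k_lh|$, $\alpha_l\in\mathbb Q_{\geq 0}$ and $\alpha:=\sum\alpha_l<1$. Its \emph{weight} is $\tau=\sum\alpha_lk_l$.

The multiplier ideal of a boundary is the pull-back of an ideal $\mathcal J\subset\oo_{\p^n}$. Indeed, change the base to a log resolution of the zero ideals of the sections of $\e(-k_l)$ defining the $D_l$. Then $D_l$ becomes $Z_l+\widetilde D_l$, where $Z_l$ comes from the base and $\widetilde D_l$ is a hyperplane subbundle. Let $Z$ be the fractional part of $\sum\alpha_lZ_l$. The divisor $Z+\sum\alpha_l\widetilde D_l$ is klt, being a convex combination of the klt divisors $Z+\alpha\widetilde D_l$. So the multiplier ideal upstairs is $\oo(-\lfloor\sum\alpha_lZ_l\rfloor)$, and the assertion follows from the birational transformation rule and flat base change. Nadel's theorem \cite[Theorem 9.4.8]{laz} now gives
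\begin{equation}\label{eq:nadel}
h^j(\e(-k)\otimes\mathcal J)=0\quad\text{for } j>0,\ k<n+1-c+\tau.
\end{equation}

It therefore suffices to find, for each $0\leq k\leq k_0$, a klt boundary of weight greater than $k-1$. For $k=0$ take $\Delta=0$. Let $k\geq 1$, and let $\Delta_0$ be a klt boundary of weight greater than $k-2$. Take a general $\sigma\in H^0(\e(-k))$, with divisor $D\subset X$, and a rational $\alpha<1$ with $\alpha k>k-1$. By Bertini's theorem, $\alpha D$ is klt outside the base locus of $|\xi-kh|$. We claim that it is klt everywhere.

If not, let $u\in(0,1]$ be the least number such that $\Delta=(1-u)\Delta_0+u\alpha D$ is not klt. This boundary is log canonical, so $\mathcal J$ is the ideal of a non-empty reduced subscheme $W\subset\p^n$. By convexity, $\pi^{-1}(W)$ lies in the base locus, so every section of $\e(-k)$ vanishes on $W$. The weight of $\Delta$ exceeds $k-2$, and hence \eqref{eq:nadel} yields $h^0(\e(-k)|_W)=0$. On the other hand, a derivative of $\sigma$ of the least order $i$ that does not vanish on $W$ is a non-zero section of $\e(-k-i)|_W$. Multiplying it by a general form of degree $i$, we reach a contradiction.
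\end{proof}

The next two lemmas will determine the Chern classes of $\e$.

\begin{lem}\label{lem:lines}
Assume that $[\e]=\sum m_j[\oo(j)]$ in $K(\p^n)$, and that $m_j\neq 0$ for at most $n-c$ non-zero integers $j$. Then $\e$ is numerically standard.
\end{lem}

\begin{proof}
For every line $L$ we have $h^1(\e_L(-1))=0$, so the spaces $H^0(\e_L(-1))$ form a bundle $\mathcal V$ of rank $c$ on the Grassmannian of lines. Its class depends additively on $[\e]$. Hence
$$\operatorname{ch}\mathcal V=\sum_jm_j\frac{e^{jy_1}-e^{jy_2}}{e^{y_1}-e^{y_2}},$$
where $y_1,y_2$ are the Chern roots of the bundle with fibres $H^0(\oo_L(1))$. In degrees less than $n$, the cohomology of the Grassmannian is the ring of symmetric polynomials in $y_1,y_2$. So we may set $y_1=y_2=t$ and work modulo $t^n$. The total Chern class of $\mathcal V$ becomes a polynomial of degree at most $c$, which we write as $\prod_{i=1}^c(1+(\rho_i-1)t)$ with $\rho_i\in\mathbb C$. We get
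$$\sum_{i=1}^ce^{\rho_it}\equiv\sum_jjm_je^{jt}\pmod{t^n}.$$
At most $n$ distinct exponents occur here. By Vandermonde's determinant, $jm_j$ is the number of indices $i$ with $\rho_i=j$. Thus $jm_j\geq 0$ for all $j$, and $c_t(\e)=\prod(1+jt)^{m_j}$ has the form \eqref{eq:numerical}.
\end{proof}

\begin{lem}\label{lem:schur}
If $\mu_1+\ell(\mu)\leq n$ then $0\leq s_\mu\leq c^{|\mu|}/f^\mu$, where $f^\mu$ is the number of standard Young tableaux of shape $\mu$.
\end{lem}

\begin{proof}
We first show that $s_\mu\geq 0$ whenever $\mu_1+\ell(\mu)\leq n+1$. Let $\omega=\xi+uh$ with $u>0$, and put $\tilde s_k=\omega^{r-1+k}h^{n-k}$. Fix $0\leq j\leq m\leq n$. As $r>n$, the classes $\omega^{j-l}h^l$, $0\leq l\leq j$, form a basis of $H^{2j}(\p(\e|_{\p^m}),\mathbb R)$. In this basis the Lefschetz form of $\omega$ has matrix $(\tilde s_{m-l-l'})$. For each $l\leq j$, the primitive part of $H^{2l}$ is one-dimensional and of type $(l,l)$. By the Hodge--Riemann relations, the determinant has sign $(-1)^{j(j+1)/2}$.

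Reversing the rows, we see that in the matrix $(\tilde s_{k-l})_{0\leq k,l\leq n}$ every minor with consecutive rows and initial columns is positive. By Fekete's lemma \cite[Lemma 2.1]{pin} and induction on the size, every minor with initial columns is then positive. Letting $u\to 0$ gives $s_\mu\geq 0$.

Now let $\mu_1+\ell(\mu)\leq n$ and $\nu\subset\mu$. By Pieri's formula, $cs_\nu=\sum s_{\nu'}$, where $\nu'$ runs over the partitions obtained by adding a box to $\nu$. All these terms are non-negative. Discarding those with $\nu'\not\subset\mu$ and iterating, we get $c^{|\mu|}\geq f^\mu s_\mu$.
\end{proof}

\begin{prop}\label{prop:numerical}
Under the assumptions of Theorem \ref{thm:main}, $\e$ is numerically standard.
\end{prop}

\begin{proof}
Write $[\e]=\sum m_j[\oo(j)]$ with $k_0-c\leq j\leq k_0+n-c$ and $m_j\in\mathbb Z$. By Proposition \ref{prop:vanishing}, $\chi(\e(-k))=0$ for $k_0<k\leq k_0+n-c$. By descending induction, $m_j=0$ for $j>k_0$. So the sum runs over the set $I$ of the $c+1$ integers in $[k_0-c,k_0]$, which contains $0$. In case (ii) we conclude by Lemma \ref{lem:lines}.

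In case (i), we show that most of the $m_j$ vanish. Fix an integer $R$ with $(R/2)^{\eps/8}\geq 128/\eps$, and set $u=\lceil\eps n/8\rceil$ and $\delta=(R/2)^{-u}$. Below, $n$ is large and the implied constants depend only on $\eps$. Consider $F(t)=S(t/n)$ and $G(t)=c_{-t/n}(\e)$ modulo $t^n$. Their product is $1$, and by Lemma \ref{lem:schur} their coefficients have absolute value at most $1$.

Let $M$ be the matrix $(s_{k-l}/n^{k-l})$, with $u+R\leq k<n$ and $0\leq l<R$. Its maximal minors are numbers $s_\mu/n^{|\mu|}$, where $\mu$ has $R$ parts, all at least $u$, and $\mu_1+R\leq n$. By the hook formula,
$$f^\mu\geq f^{(u^R)}=(uR)!\prod_{l=0}^{R-1}\frac{l!}{(u+l)!}\geq(R/2)^{uR}.$$
So these minors lie in $[0,\delta^R]$, and $\det(M^TM)\leq n^R\delta^{2R}$ by the Cauchy--Binet formula. Hence some unit vector has image under $M$ of length at most $\sqrt n\,\delta$. This is a real polynomial $Q$, of degree less than $R$ and norm $1$, such that the coefficients of $FQ$ in degrees $u+R,\dots,n-1$ have absolute value at most $\sqrt n\,\delta$. Using conjugate partitions, we find a polynomial $Q_1$ with the same property for $G$.

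Now
$$Q^2Q_1\cdot\frac{tF'}{F}=t\big((FQ)'Q-(FQ)Q'\big)\cdot GQ_1,\qquad \frac{tF'}{F}=\sum_{l\geq 1}\sum_{j\in I}m_j(j/n)^lt^l.$$
The first identity shows that the coefficients of this product are $O(n^3\delta)$ in degrees $2u+3R,\dots,n-1$. Put $\Pi(t)=t^{3R}(Q^2Q_1)(1/t)$. Since $2u+c+3R<n$, we obtain
$$\sum_{j\in I}m_j\Pi(j/n)(j/n)^l=O(n^3\delta)\quad\text{for }2u\leq l\leq 2u+c.$$
Fix $j\in I$ with $|j|\geq\eps n/4$. Combine these relations with the coefficients of the polynomial $t^{2u}\prod_{i\in I\setminus\{j\}}(t-i/n)$. The absolute values of these coefficients add up to at most $2^n$. Since $k!/n^k\geq e^{-n}$ for all $k\geq 0$, the polynomial has absolute value at least $(\eps/4)^n8^{-n}$ at $j/n$. Therefore
$$|m_j\Pi(j/n)|=O\big(n^3(64/\eps)^n\delta\big)=O(n^32^{-n}).$$
If $m_j\neq 0$ for $3R+1$ such indices $j$, Lagrange interpolation shows that the norm of $\Pi$ is $O(n^{3R+3}2^{-n})$. This is impossible, since by compactness the norm of $Q^2Q_1$ has a positive lower bound depending only on $R$. Hence $m_j\neq 0$ for at most $\eps n/2+3R\leq n-c$ non-zero integers $j$, and Lemma \ref{lem:lines} applies.
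\end{proof}

From here on we only assume that $\e$ satisfies \eqref{eq:numerical} and that
\begin{equation}\label{eq:room}
n-c\geq 2,\qquad n-c\geq\min\{c,3\sqrt c\}.
\end{equation}
Both cases of Theorem \ref{thm:main} satisfy \eqref{eq:room}. We put
$$\A=\bigoplus_{i=1}^p\oo(a_i),\quad \B=\bigoplus_{j=1}^q\oo(b_j),\quad a=\sum a_i,\quad b=\sum b_j,$$
so that $c=a+b$ and $S(t)=\prod(1+b_jt)/\prod(1-a_it)$. Expanding $s_\mu$ in the variables $a_i,b_j$, we see that it is at least the Schur polynomial $s_\mu(a_1,\dots,a_p)$. In particular,
\begin{equation}\label{eq:hook}
s_\mu>0\quad\text{if }\ell(\mu)\leq p.
\end{equation}

As $X$ is Fano and $\xi$ is nef but not ample, $\xi$ is the pull-back of an ample line bundle under the contraction $\varphi\colon X\to Y$ of an extremal ray. The fibres of $\varphi$ are finite over $\p^n$. Let $\Theta\subset X$ be the union of the contracted curves. For $T\subset X$ we write $T_x=T\cap\pi^{-1}(x)$.

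\begin{lem}\label{lem:class}
Let $T\subset X$ be an irreducible subvariety. Suppose that the general fibre of $\pi|_T$ has dimension $r-1-p'$ and that the general fibre of $\varphi|_T$ has dimension $f>p'$. Then $p'\geq p$. If moreover $p'=p$ and $\pi(T)=\p^n$, then $f=n-q$ and $[T]=d\prod(\xi-a_ih)$, where $d$ is the degree of a general $T_x$.
\end{lem}

\begin{proof}
Let $w=\dim\pi(T)\geq f$. Since $h^{w+1}[T]=0$, we can write
\begin{equation}\label{eq:class}
[T]=h^{n-w}\xi^{p'}Q(h/\xi),\qquad \deg Q\leq p',\quad Q(0)>0.
\end{equation}
For $0\leq j\leq w$, the coefficient of $t^j$ in $QS$ is $\xi^{r-1-p'+j}h^{w-j}[T]$. It is positive for $j=w-f$ and zero for $j>w-f$. Its vanishing for $w-p'\leq j\leq w$ is a square linear system in the coefficients of $Q$, with determinant $s_{((w-p')^{p'+1})}$. So $p'\geq p$ by \eqref{eq:hook}.

If $p'=p$ and $w=n$, the system has rank at least $p$, again by \eqref{eq:hook}. The polynomial $\prod(1-a_it)$ solves it because $q<n-p$. Hence $Q=d\prod(1-a_it)$. Then $QS$ has degree $q$, and so $n-f=q$.
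\end{proof}

To find points of $\Theta$ we use lines. Let $P_x\cong\p^{n-1}$ be the space of lines $L$ through $x\in\p^n$. The spaces $H^1(\e^*_L(-x))$ form a bundle $\G$ of rank $c$ on $P_x$, and the connecting maps give a morphism $\e_x^*\otimes\oo\to\G$. A non-zero $\lambda\in\e_x^*$, viewed as a section of $\G$, vanishes at $L$ exactly when it extends to a section of $\e_L^*$. Since $\e_L$ is nef, this extension is unique and nowhere zero, so it lifts $L$ to a contracted curve through $[\lambda]$. The pairs $([\lambda],L)$ of this kind form the zero locus
$$M_x\subset\pi^{-1}(x)\times P_x$$
of a section of $\oo(1)\boxtimes\G$.

\begin{prop}\label{prop:exceptional}
The image of $M_x$ in $\pi^{-1}(x)$ has codimension at most $p$, and $\Theta$ has codimension exactly $p$ in $X$. Every component $T$ of $\Theta$ of codimension $p$ dominates $\p^n$, has class $d\prod(\xi-a_ih)$ with $d$ as above, and the general fibre of $\varphi|_T$ has dimension $n-q$.
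\end{prop}

\begin{proof}
The class of $\G$ depends additively on $[\e]$, which gives
$$c_t(\G)=\prod_{i=1}^p\prod_{l=0}^{a_i-1}(1-lt)\cdot\prod_{j=1}^q\prod_{l=1}^{b_j}(1+lt).$$
So $c_{c-p}(\G)\neq 0$. This number is the top Chern class of $\oo(1)\boxtimes\G$ on any product of linear subspaces $\p^p\times\p^{c-p}$. Hence $M_x$ meets every such product, which proves the first assertion. It follows that $\Theta$ has codimension $p''\leq p$.

Let $T$ be a component of codimension $p''$, and let $p',f$ be as in Lemma \ref{lem:class}. The inequality of Ionescu and Wi\'sniewski \cite[Theorem 1.1]{wis} says that every component of a non-trivial fibre of $\varphi$ has dimension at least $p''+\ell-1$, where $\ell$ is the least anticanonical degree of a contracted rational curve. Here $\ell\geq n+1-c\geq 3$, so $f>p''\geq p'$. Lemma \ref{lem:class} gives $p'=p''=p$. Thus $\pi(T)=\p^n$, and the same lemma gives the rest.
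\end{proof}

\begin{prop}\label{prop:linear}
Assume that $p\geq 1$ and $2q<n$. Then $\e$ has a saturated subsheaf $\A'$ of rank $p$ and degree $a$ which is ample on a general line and contains the image of every morphism $\oo(k)\to\e$ with $k\geq 1$.
\end{prop}

\begin{proof}
Let $x$ be general, and let $C_1,C_2\subset\e_x^*$ be the cones over two components of $\Theta_x$ of codimension $p$, possibly equal. Take non-zero $\lambda_i\in C_i$ with $\lambda_1+\lambda_2\neq 0$. By Proposition \ref{prop:exceptional}, $[\lambda_i]$ lies on a contracted variety $Z_i$ of dimension at least $n-q$. As $\xi$ is trivial on $Z_i$, the vector $\lambda_i$ extends to a section of $\pi^*\e^*$ on $Z_i$. Since $2q<n$, there is a complete curve in $Z_1\times_{\p^n}Z_2$ through $([\lambda_1],[\lambda_2])$. On its normalization the sum of the two sections has no zeros, because $\e$ is nef. So $[\lambda_1+\lambda_2]\in\Theta$. Comparing dimensions, we see that $C_1=C_2$ is a linear subspace.

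Thus $\Theta$ has a unique component $T$ of codimension $p$, and its general fibre $T_x$ is linear. This defines a rational section of a Grassmann bundle of $\e$, and hence a torsion-free quotient $\ff=\e/\A'$ with $\operatorname{rk}\A'=p$. The class of $T$ gives $c_1(\A')=a$ and $c_1(\ff)=b$. For $k\geq 1$, sections of $\xi-kh$ vanish on $\Theta$, so every morphism $\oo(k)\to\e$ factors through $\A'$. It remains to prove ampleness.

Let $\Sigma$ be the indeterminacy locus of the rational section. Over its complement, $\ff$ is locally free and $T=\p(\ff)$. Over a point $x'\in\Sigma$, the closure of the graph has a connected fibre of positive dimension, by Zariski's main theorem. So every component of $T_{x'}$ has dimension at least $r-p$. Applying Lemma \ref{lem:class} to the components of $T\cap\pi^{-1}(\Sigma)$, we find that a general fibre of $\varphi|_T$ meets $\pi^{-1}(\Sigma)$ in dimension at most $p-1$.

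Let $[\lambda]\in T$ be a very general point, lying over $x$, and let $C\subset P_x$ be the fibre of $M_x$ over $[\lambda]$. It is non-empty by Proposition \ref{prop:exceptional}. Near $[\lambda]$ we have $\Theta=T$, and $M_x$ is locally defined by $c$ equations. Hence $\dim C\geq n-1-c+p\geq p$. The lifts of the lines of $C$ lie in the fibre of $\varphi|_T$ through $[\lambda]$, so some $L\in C$ avoids $\Sigma$. Its lift passes through a very general point of the smooth variety $\p(\ff|_{\p^n\setminus\Sigma})$, so it has nef normal bundle \cite[II.3.11]{kol}. This normal bundle has degree $n-1-b$. Therefore $C$ has codimension at least $b$ in $P_x$ at $L$.

Choose a $p$-dimensional subspace $\Lambda\subset\e_x^*$ whose projectivization misses $\Theta_x$. Then $\e_x^*=\Lambda\oplus\ff_x^*$, and $\Lambda\otimes\oo$ is a subbundle of $\G$. Let $\bar\lambda$ be the image of $\lambda$ in the quotient bundle $\bar\G$. Its zero locus coincides with $C$ near $L$. Indeed, at a nearby zero some $\lambda+\lambda'$ vanishes in $\G$, with $\lambda'\in\Lambda$ small. Then $[\lambda+\lambda']\in T_x$, which forces $\lambda'=0$.

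Near $L$, the spaces $H^1(\ff^*_{L'}(-x))$ form a bundle $\G'$ of rank $b$, and $\bar\lambda$ is the image of a section of $\G'$ that vanishes at $L$. So $\bar\lambda\in\mathfrak mM$, where $M$ is the image of $\G'\to\bar\G$ over the local ring at $L$ and $\mathfrak m$ is the maximal ideal. By the generalized principal ideal theorem \cite[Theorem 1.1]{e-e}, the values of all linear forms of $M$ on an element of $\mathfrak mM$ generate an ideal of height at most $\operatorname{rk}M$. This ideal contains the equations of the zero locus of $\bar\lambda$. Hence $\operatorname{rk}M=b$.

It follows that for a general line $L'$ through $x$ the map
$$\Lambda\oplus H^1(\ff^*_{L'}(-x))\to H^1(\e^*_{L'}(-x))$$
is injective. By the sequence $0\to\ff^*_{L'}\to\e^*_{L'}\to(\A'_{L'})^*\to 0$, this means that $H^0((\A'_{L'})^*(-x))=0$ and that $(\A'_x)^*\cong\Lambda$ injects into $H^1((\A'_{L'})^*(-x))$. So $H^0((\A'_{L'})^*)=0$, that is, $\A'_{L'}$ is ample.
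\end{proof}

We will control the zeros of sections of $\e(-k)$ by the following inequality. It is an equality for $\oo_{\p^l}(k)^{\oplus z}$.

\begin{lem}\label{lem:okounkov}
Let $Z\subset\p^n$ be an irreducible subvariety of dimension $l\geq 1$. Let $T$ be an irreducible projective variety of dimension $g$, finite over $\p(\e|_Z)$, which over a dense open subset of $Z$ is the projectivization of a quotient bundle of $\e|_Z$. Assume that for some $k\geq 1$ the line bundle $\oo_T(\xi-kh)$ has $z\geq 1$ sections that are linearly independent on a general fibre. Then
$$l\,(\xi^g\cdot T)\geq k(l+z-1)\,(\xi^{g-1}h\cdot T).$$
\end{lem}

\begin{proof}
Let $\p^{\rho-1}$ be the fibre over a general $x\in Z$. Choose coordinates on it whose first $z$ members are the given sections. Take the flag in $T$ obtained by pulling back an admissible flag of $Z$ at $x$ and continuing with the coordinate flag of the fibre. The valuation of a section of $d\xi+uh$ along this flag is a pair $(v,w)\in\mathbb N^l\times\mathbb N^\rho$, where $w$ is the exponent of a monomial of degree $|w|=d$.

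By \cite[Theorems A and B]{l-m}, there is a closed convex cone $\mathcal C\subset\mathbb R^l\times\mathbb R^\rho\times\mathbb R$, containing all these points $(v,w,u)$, whose slice over an ample class $d\xi+uh$ is the Okounkov body of that class. This slice has volume $((d\xi+uh)^g\cdot T)/g!$. The cone $\mathcal C$ contains:
\begin{itemize}
\item $(0,0,1)$, coming from a linear form that does not vanish at $x$;
\item $(0,\mathbf e_j,-k)$ for $j\leq z$, coming from the given sections;
\item $(0,\mathbf e_j,0)$ for all $j$, since for $u>0$ the sections of large multiples of $\xi+uh$ surject onto those of the fibre, and $\mathcal C$ is closed.
\end{itemize}
Let $V(w,u)$ be the volume of $\{v:(v,w,u)\in\mathcal C\}$. It is homogeneous of degree $l$, and $V(w,u)$ decreases to $V(w,0)$ as $u$ decreases to $0$. So for $u\geq 0$,
$$\Psi(u):=\int_{\mathbb R^\rho_{\geq 0}}V(w,u)e^{-|w|}\,dw=\sum_{j=0}^l(\xi^{g-j}h^j\cdot T)\frac{u^j}{j!}.$$

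Fix $u>0$. Given $w$ with $\tau:=w_1+\dots+w_z>0$, let $w^+$ be obtained by rescaling $w_1,\dots,w_z$ so that their sum becomes $\tau^+=\tau+lu/k$. Put $\eta=(z-1)u/(k\tau^+)$. Both $(0,w^+-w,-lu)$ and $\eta\,(0,w^+,-k\tau^+)$ lie in $\mathcal C$. Adding them, we get
$$V\big(w,(l+z-1)u\big)\leq V\big((1+\eta)w^+,0\big)=(1+\eta)^lV(w^+,0).$$
Moreover $dw=(\tau/\tau^+)^{z-1}dw^+$, and
$$(1+\eta)^l\Big(\frac{\tau}{\tau^+}\Big)^{z-1}=\Big(1+\frac{(z-1)u}{k\tau^+}\Big)^l\Big(1-\frac{lu}{k\tau^+}\Big)^{z-1}\leq 1.$$
Since $|w^+|=|w|+lu/k$, it follows that $\Psi((l+z-1)u)\leq e^{lu/k}\Psi(0)$. Now compare the derivatives at $u=0$.
\end{proof}

For $k\geq 0$, let $m_k$ be the number of indices $i$ with $a_i=k$, and put
$$\A_k=\bigoplus_{a_i\geq k}\oo(a_i),\qquad \gamma_k=b+\sum_{a_i\leq k}a_i.$$
Given a morphism $\A_k\to\e$, let $d_k$ be the dimension of the set of pairs formed by a point of $\p^n$ and a one-dimensional subspace of the kernel at that point. We put $d_k=-1$ if this set is empty. The locus where the kernel has dimension $u\geq 1$ thus has dimension at most $d_k-u+1$.

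\begin{lem}\label{lem:subvariety}
Assume that $m_k\geq 1$. Let $\A_{k+1}\to\e$ be a morphism with degeneracy locus $\Sigma$ and cokernel $\ff$, and let $Z\subset\p^n$ be an irreducible subvariety of dimension $l\geq d_{k+1}+3$.
\begin{enumerate}
\item[(i)] If $\ff(-k-1)|_{Z\setminus\Sigma}$ has $z\geq 1$ generically independent sections, then
$$l+(k+1)(z-1)\leq\gamma_k\quad\text{and}\quad 2l+(k+1)(z-1)\leq\gamma_k+km_k.$$
\item[(ii)] If $\ff(-k-2)|_{Z\setminus\Sigma}$ has a non-zero section, then $2l\leq\gamma_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho$ be the rank of $\ff$. The scheme $\p(\ff|_Z)$ is cut out in $\p(\e|_Z)$ by divisors of classes $\xi-a_ih$, $a_i>k$. So its components have dimension at least $g=l+\rho-1$. Its part over $\Sigma$ has dimension at most $d_{k+1}+\rho\leq g-2$. Hence it is an irreducible, generically reduced, proper intersection, and the given sections extend to its normalization $T$. Write
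$$F(t)=\sum u_jt^j=\prod_j(1+b_jt)\Big/\prod_{a_i\leq k}(1-a_it),\qquad\theta=u_l/u_{l-1}.$$
Then $\xi^g\cdot T=u_l\deg Z$ and $\xi^{g-1}h\cdot T=u_{l-1}\deg Z$. Lemma \ref{lem:okounkov} gives $l\theta\geq(k+1)(l+z-1)$ in case (i), and $\theta\geq k+2$ in case (ii).

The positive sequence $(u_j)$ is a convolution of log-concave sequences, hence log-concave. So $u_{l-j}\leq u_l\theta^{-j}$. Compare the coefficients of $t^{l-1}$ in
$$F'=\sum_{a_i\leq k}\frac{a_iF}{1-a_it}+\sum_j\frac{b_jF}{1+b_jt}.$$
After dividing by $u_l$, we get
$$l\leq\sum_{a_i\leq k}\frac{a_i}{\theta-a_i}+\frac b\theta\leq\frac{km_k}{\theta-k}+\frac{\gamma_{k-1}}{\theta-k+1}.$$
As $\theta\geq k+1$, this implies $l(\theta-k)\leq\gamma_k$ and $l(\theta-k+1)\leq\gamma_k+km_k$. Both assertions follow.
\end{proof}

\begin{prop}\label{prop:injection}
There is an injective morphism of sheaves $\A\to\e$.
\end{prop}

\begin{proof}
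We may assume $p\geq 1$. For $1\leq k\leq\max a_i$ we have $k+b\leq c<n$, so $\chi(\e(-k))=h^0(\A(-k))>0$. If $k_0<\max a_i$, this contradicts Proposition \ref{prop:vanishing} for $k=k_0+1$. Hence $k_0\geq\max a_i$, and the same proposition gives
\begin{equation}\label{eq:count}
h^0(\e(-k))=h^0(\A(-k))\quad\text{for }1\leq k\leq\max a_i.
\end{equation}
This settles the case $p=1$, so we assume $c\geq 2$.

We construct injections $\A_k\to\e$ by descending induction on the values $k$ taken by the $a_i$. Let $e_k$ be the number of such values greater than $k$. The induction hypothesis is that we have an injection $\A_{k+1}\to\e$ with
\begin{equation}\label{eq:induction}
d_{k+1}+2\leq c-\frac{\gamma_k}{2}+2e_k+
\begin{cases}0&\text{if }k\geq 2,\\ m_2/2&\text{if }k=1.\end{cases}
\end{equation}
For $k=\max a_i$ this reads $1\leq c/2$. Write $m=m_k$, and let $\Sigma,\ff$ be as in Lemma \ref{lem:subvariety}. By \eqref{eq:count}, a complement $U$ of $H^0(\A_{k+1}(-k))$ in $H^0(\e(-k))$ has dimension $m$. It defines a morphism $\A_k\to\e$, which we have to show is injective.

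Suppose first that $k=1$ and $2q<n$. The morphism factors through the sheaf $\A'$ of Proposition \ref{prop:linear}. Let $\mathcal Q$ be $\A'/\A_2$ modulo torsion. It has rank $m$ and degree at most $m$, and it is ample on a general line. So $\mathcal Q(-1)$ is trivial on a general line. In particular $\A_2$ has the same degree as its saturation, hence is saturated, and $U\subset H^0(\mathcal Q(-1))$. A section of $\mathcal Q(-1)$ vanishing at a general point vanishes on the general lines through it, so it is zero. Thus $\A\to\e$ is injective, and the proof is complete in this case.

Suppose now that $k\geq 2$ or $2q\geq n$. As $(e_k+1)(e_k+2)/2\leq c$, condition \eqref{eq:room} gives $2e_k\leq n-c$. If $k\geq 2$ then $\gamma_k\geq 2m$. If $k=1$ then $b\geq q>c/2$, so $b>a\geq m+m_2$ and $\gamma_1-m_2\geq 2m$. In both cases \eqref{eq:induction} yields
\begin{equation}\label{eq:small}
d_{k+1}+2\leq n-m.
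\end{equation}
In particular $\Sigma$ has codimension at least $2$, so $\ff$ is torsion-free. We regard the elements of $U$ as sections of the bundle $\ff(-k)$ on $\p^n\setminus\Sigma$.

Let $0\neq\sigma\in U$, and let $Z$ be a component of its zero locus, of dimension $l<n$. Let $z\leq n-l$ be the generic rank of the subsheaf of $\ff(-k-1)|_Z$ generated by the first derivatives of $\sigma$. Then
\begin{equation}\label{eq:nonreduced}
l\geq d_{k+1}+3\quad\Longrightarrow\quad z<n-l.
\end{equation}
Indeed, if $z=n-l$ then Lemma \ref{lem:subvariety}(i) gives $n-1+k(z-1)\leq c$, contrary to \eqref{eq:room}.

Assume that $\A_k\to\e$ is not injective. Over a dense open subset of $\p^n$, the pairs $(x,\sigma)$ with $\sigma\in U$ and $\sigma(x)=0$ form a non-zero vector bundle. By generic smoothness, the general non-empty fibre of its projection to $U$ is smooth. This gives a section $\sigma\neq 0$ whose zero scheme has a generically reduced component, of dimension $l\geq n-m+1$. For that component $z=n-l$, which contradicts \eqref{eq:small} and \eqref{eq:nonreduced}. So $\A_k\to\e$ is injective.

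To continue the induction we must bound $d_k$ when $k\geq 2$. Put
$$D=\max\{\gamma_k/2,\ d_{k+1}+2\}\leq c-\gamma_k/2+2e_k.$$
We claim that for all $\sigma$ and $Z$ as above,
\begin{equation}\label{eq:zeros}
l\leq D+1+\frac{km}{k+3}.
\end{equation}
We may assume $l>D$, so $z<n-l$ by \eqref{eq:nonreduced}. At a general $x\in Z$ there is then a vector $v\in\mathbb C^{n+1}$, not tangent to the cone over $Z$, with $\partial_v\sigma(x)=0$. The zero locus of $\partial_v\sigma$ on $Z$ has a component $Z'$ through $x$ of dimension at least $l-z$. Since $\sigma$ does not vanish identically on the line through $x$ in the direction $v$, there is a least $i\geq 2$ such that $\partial_v^i\sigma$ does not vanish identically on $Z'$. Multiplying it by a general form of degree $i-2$, we get a non-zero section of $\ff(-k-2)|_{Z'}$. By Lemma \ref{lem:subvariety}(ii), $\dim Z'\leq D$, and hence $z\geq l-D>0$. Now Lemma \ref{lem:subvariety}(i) gives
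$$2l+(k+1)(l-D-1)\leq 2D+km,$$
which proves \eqref{eq:zeros}.

The part over $\Sigma$ of the set defining $d_k$ has dimension at most $d_{k+1}+m$. The rest maps to the projective space of $U$, with fibres bounded by \eqref{eq:zeros}. Therefore
$$d_k\leq D+m+\frac{km}{k+3}\leq D+\frac{km}2+\begin{cases}0&\text{if }k\geq 3,\\ m/2&\text{if }k=2.\end{cases}$$
If $k'$ is the next smaller value of the $a_i$, then $\A_{k'+1}=\A_k$, $\gamma_{k'}=\gamma_k-km$ and $e_{k'}=e_k+1$. So \eqref{eq:induction} holds for $k'$.
\end{proof}

\begin{prop}\label{prop:generated}
The bundle $\e$ is globally generated.
\end{prop}

\begin{proof}
Let $\ff$ be the cokernel of an injection $\A\to\e$. Then $\p(\ff)=X_1\cap\dots\cap X_p$, with $X_i\in|\xi-a_ih|$. We first show that this scheme is integral. Put $T_0=X$, and let $T_j$ be the unique component of $X_1\cap\dots\cap X_j$ that dominates $\p^n$. As cycles, $T_{j-1}\cdot X_j=T_j+R_j$ with $R_j$ effective. Every $X_i$ contains $\Theta$, so $T_p$ is a component of $\Theta$ as in Proposition \ref{prop:exceptional}, with $d=1$. Thus $[T_p]=\prod(\xi-a_ih)$, that is,
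$$\sum_{j=1}^p[R_j]\prod_{i>j}(\xi-a_ih)=0.$$
There are no relations between $\xi$ and $h$ in degree $p$. By \eqref{eq:class}, which holds for any subvariety, the term of lowest degree in $h$ of a non-zero summand has positive coefficient. Hence all $R_j$ vanish. So $T:=\p(\ff)$ is an irreducible and generically reduced complete intersection, and is therefore integral. In particular $\A\to\e$ does not degenerate along a divisor, and $\ff$ is torsion-free.

Put $N=r-p+q$, so that $[\ff]=N[\oo]-[\B^*]$. As $b\leq n$, we have $\chi(\wedge^j\B^*)=0$ for $j\geq 1$. The Koszul complex then gives, for $m\gg 0$,
$$\chi(\oo_T(m\xi))=\sum_j(-1)^j\chi\big(S^{m-j}(\oo^{\oplus N})\otimes\wedge^j\B^*\big)=\binom{m+N-1}{N-1}.$$
Let $\psi\colon T\to Y'$ be the Stein factorization of $\varphi|_T$, and write $\xi|_T=\psi^*H$ with $H$ ample. The numbers $\xi^{r-1-p+j}h^{n-j}[T]$ are the coefficients of $\prod(1+b_jt)$, so $\dim Y'=N-1$. By the Leray spectral sequence, comparison of leading coefficients gives
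$$H^{N-1}\cdot\sum_i(-1)^i\operatorname{rk}R^i\psi_*\oo_T=1.$$
Hence $H^{N-1}=1$.

By Proposition \ref{prop:vanishing}, $h^0(\e)=h^0(\A)+N$. Since $\ff$ is torsion-free, the sections of $\e$ vanishing on $T$ are those of $\A$. So $H^0(\e)$ gives $N$ independent sections of $H$. By \cite[Theorem 1.1]{k-o}, an irreducible variety of dimension $N-1$ with an ample line bundle of degree $1$ having $N$ independent sections is $(\p^{N-1},\oo(1))$. Hence these sections have no common zero on $T$. This means that $H^0(\e)$ generates $\ff$, and therefore it generates $\e$.
\end{proof}

It remains to identify the relations among the generators.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:reduction} and Propositions \ref{prop:numerical}, \ref{prop:injection} and \ref{prop:generated}, we may assume that $\e$ is globally generated, satisfies \eqref{eq:numerical} and contains $\A$. A complement of $H^0(\A)$ in $H^0(\e)$ gives an exact sequence
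$$0\to\mathcal K\to\A\oplus\oo^{\oplus N}\to\e\to 0,$$
where $\mathcal K$ is a vector bundle of rank $q$ and degree $-b$. The evaluation map of $\e$ factors through $\A\oplus\oo^{\oplus N}$, so we also have an exact sequence
$$0\to\mathcal K^*\to P(\e)\to P(\A)\to 0.$$
The bundle $P(\e)$ is nef and numerically standard, with the roles of $\A$ and $\B$ exchanged. Proposition \ref{prop:injection} gives an injection $\B\to P(\e)$; the trivial summands added there are irrelevant, as $h^0(\B^*)=0$. This injection factors through $\mathcal K^*$ because $h^0(P(\A)(-1))=0$. Since $\B$ and $\mathcal K^*$ have the same rank and degree, $\mathcal K\cong\B^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In case (i), the dual of \eqref{eq:standard} shows that $\oo^{\oplus N}\to\B$ is the evaluation map of $\B$. Every morphism $\A^*\to\B$ factors through it, so $\e\cong\A\oplus P(\B)$. As $\e$ is globally generated, (ii) follows from (i) and \cite[Lemma 1]{su2}. For (iii), note that $c_n(\e)>0$ if $q\geq 1$.
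\end{proof}

\begin{rem}
We do not know whether the conclusion of Theorem \ref{thm:main} holds in the whole range $c_1\leq n-2$. The term $\eps n$ is needed only in Proposition \ref{prop:numerical}. The rest of the proof shows, for every $n\geq 3$, that a numerically standard nef bundle with $c_1\leq n-3\sqrt n$ is standard.
\end{rem}

\begin{rem}
Even for global generation alone, the bound on $c_1$ cannot be better than linear in $n$. Let $\G$ be the pull-back of $\Omega_{\p^n}(2)$ under the map that squares the coordinates. Then $H^1(\G)$ is the part of degree $4$ of $\mathbb C[x_0,\dots,x_n]/(x_0^2,\dots,x_n^2)$, which is non-zero for $n\geq 3$. A non-split extension $0\to\G\to\e\to\oo\to 0$ is nef, has $c_1=2n-2$, and is not globally generated.
\end{rem}

\begin{rem}\label{rem:methods}
The contraction $\varphi$ is the main tool of \cite{p-s-w}, and Kodaira vanishing on $\p(\e)$ is used throughout \cite{ohn}. The exchange of $\e$ and $P(\e)$ appears in \cite{su2} and \cite{a-c-m1}. The proof of Proposition \ref{prop:vanishing} combines the Kawamata--Shokurov method of lifting sections from a non-klt locus with differentiation of sections, in the spirit of \cite{e-k-l}. The use of Hodge theory on $\p(\e)$ to bound characteristic numbers, as in Lemma \ref{lem:schur}, goes back to Bloch and Gieseker \cite{b-g} and was developed by Ross and Toma \cite{r-t}. Proposition \ref{prop:numerical} was suggested by the classification of totally positive sequences due to Aissen, Schoenberg, Whitney and Edrei (see \cite{edr}).
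\end{rem}

\end{document}
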